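\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Affine canonical extensions of projective manifolds}
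\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A K\"ahler class on a projective manifold $X$ determines a twisted cotangent bundle $Z$, the canonical extension of $X$. We prove in all dimensions that $Z$ is an affine variety if and only if the tangent bundle of $X$ is nef and big. This is the affine part of a conjecture of Greb--Wong and H\"oring--Peternell. We treat $Z$ as an open Calabi-Yau manifold with a smooth divisor at infinity, and the main step is to show that its compactification is log Fano. Deformation to the normal cone then exhibits every affine canonical extension as a smoothing of a symplectic cone. In dimension at most five, $X$ must be rational homogeneous.
\end{abstract}
\maketitle

\section{Introduction}

We start with the definition of the canonical extension; see \cite{Don, GW} for background. Throughout, $X$ is a connected complex projective manifold of dimension $n\geq 1$, $\kappa$ is a K\"ahler form on $X$ whose class need not be rational, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

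\begin{definition}\label{d:Z}
Cover $X$ by coordinate balls $X_j$ on which $\kappa=dd^c\rho_j$. The $1$-forms $\gamma_{jk}=\partial(\rho_j-\rho_k)$ are closed and holomorphic. The \emph{canonical extension} $Z\to X$ is the affine bundle obtained by gluing $T^*X_j$ to $T^*X_k$ via $p\mapsto p+\gamma_{jk}$.
\end{definition}

Adding a hyperplane to each fibre gives a $\P^n$-bundle $P=Z\cup D$. In Grothendieck's notation, $P=\P(V)$ and $D=\P(T_X)$, where $0\to\cO_X\to V\to T_X\to 0$ is the extension defined by $[\kappa]$, and $\cO_P(D)$ is the tautological line bundle. We give $Z$ the algebraic structure induced by $P$. As usual, $T_X$ is called nef or big if $\cO_D(D)$ is.

The tautological forms $\alpha_j=\sum p_i\,dx_i$ on $T^*X_j$ satisfy $\alpha_k=\alpha_j+\gamma_{jk}$. Hence $\sigma=d\alpha_j$ is a holomorphic symplectic form on $Z$, and $\Omega=\sigma^n$ is a holomorphic volume form. Near $D$ we use the coordinates $t=1/p_1$ and $q_i=p_i/p_1$ ($i\geq2$). The Poisson bivector and the local Liouville vector field are then
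\begin{equation}\label{e:local}
\begin{split}
\pi&=\sum\partial_{p_i}\wedge\partial_{x_i}=t\Big(\sum_{i\geq2}\partial_{q_i}\wedge\partial_{x_i}-\Big(t\partial_t+\sum_{i\geq2}q_i\partial_{q_i}\Big)\wedge\partial_{x_1}\Big),\\
Y_j&=\sum p_i\partial_{p_i}=-t\partial_t.
\end{split}
\end{equation}
The form $\Omega$ has a pole of order $n+1$ along $D$, so that $-K_P=(n+1)D$.

Greb and Wong \cite{GW} showed that $T_X$ is big if $Z$ is affine, and that $Z$ is affine if $T_X$ is nef and big. Following their questions, H\"oring and Peternell \cite{HP} conjectured that $Z$ is affine exactly when $T_X$ is nef and big, and Stein exactly when $T_X$ is nef. To our knowledge, the affine statement has been proved only in dimension at most three and for special classes of manifolds \cite{GW,HP}. See \cite{Mul} for work on the Stein statement.

Our approach comes from Conlon and Hein's classification of asymptotically conical Calabi-Yau manifolds \cite{CH}. They compactify such a manifold by a divisor, a multiple of which is anticanonical. This relation gives the vanishing theorem needed to degenerate the manifold to the normal cone of the divisor. The pair $(P,D)$ satisfies the same relation, and its normal cone is $T^*X$ away from the zero section. However, the normal bundle in \cite{CH} is positive by assumption, whereas here its positivity is what has to be proved: affineness only says that the boundary supports an ample divisor after blowing up. We show that the symplectic form forces the compactification to be of Fano type anyway.

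\begin{mtheorem}\label{t:fano}
If $Z$ is affine, then there is an effective $\Q$-divisor $\Delta$ on $P$ such that $(P,\Delta)$ is klt and $-(K_P+\Delta)$ is ample.
\end{mtheorem}

This makes Mori theory available on $P$. If $D$ were not nef, we could then compare $P$ with the normal cone of $D$ along an extremal curve, and this comparison turns out to contradict affineness.

\begin{mtheorem}\label{t:main}
The canonical extension $Z$ is affine if and only if $T_X$ is nef and big. In particular, affineness does not depend on the K\"ahler class.
\end{mtheorem}

The degeneration argument of \cite{CH} now applies to $Z$.

\begin{mcor}\label{c:cone}
If $Z$ is affine, then $Z_0=\Spec\bigoplus_m H^0(X,\Sym^mT_X)$ is a normal affine cone with symplectic resolution $T^*X\to Z_0$, and $Z$ is the general fibre of a $\C^*$-equivariant deformation of $Z_0$ of negative weight.
\end{mcor}

\begin{proof}
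By Theorem \ref{t:main}, $V$ is nef, so that $D=-\frac1{n+1}K_P$ is nef and big. It is therefore semiample by the base point free theorem. This gives the first assertion, and shows that $S=\bigoplus_m H^0(P,mD)$ is finitely generated. Kawamata--Viehweg vanishing gives $H^1(P,mD)=0$ for $m\geq0$. Thus, if $s_D\in S_1$ defines $D$, then $S/(s_D)$ is the coordinate ring of $Z_0$. The deformation is $s_D:\Spec S\to\C$.
\end{proof}

\begin{mcor}\label{c:class}
If $Z$ is affine, then $X$ is a Fano manifold. For $n\leq5$, $Z$ is affine if and only if $X$ is rational homogeneous.
\end{mcor}

\begin{proof}
Theorem \ref{t:fano} and Kawamata--Viehweg vanishing give $\chi(\cO_X)=\chi(\cO_P)=1$. A projective manifold with nef tangent bundle and $\chi(\cO_X)\neq0$ is Fano \cite[Proposition 3.10]{DPS}. Fano manifolds of dimension at most five with nef tangent bundle are rational homogeneous; see \cite{Kan} and the references there. Conversely, rational homogeneous manifolds have nef and big tangent bundle.
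\end{proof}

\begin{remark}
The Campana--Peternell conjecture would remove the restriction $n\leq5$. We do not prove the Stein part of the conjecture of \cite{HP}: the proof of Theorem \ref{t:fano} needs regular functions on $Z$.
\end{remark}

\begin{remark}
Theorem \ref{t:fano} rests on an integrated Bochner inequality. Deriving such inequalities from metrics with prescribed, regularised Ricci curvature is the method of Enoki \cite{En} and Guenancia \cite{Gue}. Concentrating Monge--Amp\`ere mass near a subvariety is due to Demailly and P\u{a}un \cite{DP}. The vector field in Section \ref{s:main} expresses a fact familiar from Kaledin's twistor deformations \cite{Kal}: such a deformation is infinitesimally trivial wherever the twisting line bundle is trivial.
\end{remark}

\section{Proof of Theorem \ref{t:fano}}\label{s:fano}

In this section $Z$ is affine and $N=2n=\dim P$. We deduce Theorem \ref{t:fano} from a bound on the poles of $\Omega$, which needs some notation.

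\begin{definition}
A \emph{model} is a smooth projective compactification $P'$ of $Z$, with a morphism $P'\to P$ extending the identity, whose boundary is a simple normal crossing divisor that supports an ample divisor. A \emph{divisor at infinity} is a boundary component of a model; we identify it with its strict transforms. A \emph{polarisation} is an effective ample $\Q$-divisor $G$ on a model, supported on the boundary, with coefficient $1$ along $D$.
\end{definition}

Models are obtained by blowing up, at infinity, the projective closure of an affine embedding of $Z$. Every prime divisor over $P$ with centre in $D$ is a divisor at infinity. For such a divisor $E$, let $d(E)$ and $G(E)$ be its coefficients in the pullbacks of $D$ and $G$. Viewing $H^0(P,mD)$ as a space of functions on $Z$, put
$$A(E)=1+\ord_E\Omega,\qquad U_m(E)=\frac1m\max_{0\neq f\in H^0(P,mD)}(-\ord_Ef),\qquad U=\sup_mU_m.$$
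The log discrepancy of $E$ over $P$ is $A_P(E)=A(E)+(n+1)d(E)$. Since $D$ is smooth, and since multiples of a polarisation $G$ are globally generated,
\begin{equation}\label{e:basic}
A_P\geq d,\qquad A\geq-nd,\qquad G\leq U\leq d.
\end{equation}
We will use three facts about these functions, proved in Appendix \ref{s:app}.

\begin{prop}\label{p:approx}
\begin{enumerate}
\item[{\rm(i)}] There are $b,C>0$ such that $U\geq bd$, and $U-U_m\leq Cd/m$ for all large $m$.
\item[{\rm(ii)}] Given $\eta>0$ and a divisor $E_0$ at infinity, there is a polarisation $G$ on a model containing $E_0$ such that $G\geq(1-\eta)U$ at every divisor at infinity.
\item[{\rm(iii)}] Given $\epsilon>0$ and a model $P_1$, there is a polarisation $\Lambda$ on a model $P'$ dominating $P_1$ such that $\frac12\vol(D)\leq\Lambda^N\leq\vol(D)$ and
$$\sum_{F\neq D}A_P(F)\,F\cdot\Lambda^{N-1}\leq\epsilon,$$
where $F$ runs over the boundary components of $P'$.
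\end{enumerate}
\end{prop}

The bound on $\Omega$ is as follows. Notice that equality holds for $E=D$.

\begin{theorem}\label{t:lc}
Every divisor $E$ at infinity satisfies $A(E)+nU(E)\geq0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:fano}, assuming Theorem \ref{t:lc}]
The base ideal of $|mD|$ is trivial on $Z$ and has order $m(d-U_m)(E)$ along $E$. For large $m$, Proposition \ref{p:approx}(i) gives
$$A_P-(n+1)(d-U_m)=A+(n+1)U_m\geq U-(n+1)(U-U_m)>0.$$
Take $m>n+1$, and let $\Delta_0$ be $\frac{n+1}m$ times a general member of $|mD|$. By Bertini's theorem on a log resolution of the base ideal, $(P,\Delta_0)$ is klt. Also $K_P+\Delta_0\sim_\Q0$. Since $D$ is big, $\Delta_0\sim_\Q H+\Delta_1$ with $H$ ample and $\Delta_1$ effective. Then $\Delta=(1-s)\Delta_0+s\Delta_1$ works for small rational $s>0$.
\end{proof}

The idea behind Theorem \ref{t:lc} is this. If it failed, we could find K\"ahler metrics with an upper Ricci bound that carry a small mass $\epsilon$ very far out along a divisor $E\neq D$. By \eqref{e:local}, the pair $(\pi,Y_j)$ vanishes along $D$, and the Bochner formula then forces it to decay along $E$ too. But $Y_j$ cannot decay, because it has divergence $n$.

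\begin{proof}[Proof of Theorem \ref{t:lc}]
Suppose that $-A(E_0)>(n+\theta)U(E_0)$ for some $E_0$ and some $\theta\in(0,1)$.

\medskip\noindent\emph{Step 1: An extremal divisor.}
Take $G$ as in Proposition \ref{p:approx}(ii) with $\eta$ small, on a model $P_1$. Let $c$ be the maximum of $-A/G$ over the boundary components of $P_1$. By \eqref{e:basic}, $n+\theta<c\leq2n/b$. In particular, the maximum is not attained at $D$. After decreasing one coefficient of $G$ slightly, it is attained at exactly one component $E$. Since the upper bound on $c$ does not depend on $\eta$, we can arrange that
\begin{equation}\label{e:close}
(c+2)(U-G)\leq\tfrac12\theta G\quad\text{at every divisor at infinity.}
\end{equation}

For a boundary component $F$, let $s_F$ be its defining section, and use Hermitian metrics with $|s_F|\leq1$. Choose these so that $g=-\sum G(F)\log|s_F|^2$ is a potential on $Z$ for a K\"ahler form $\omega_G$ on $P_1$.

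Fix a chart $X_j$ that meets the image of $E$. Near a general point of $E$ above $X_j$, take coordinates $(z_1,z')$ on $P_1$ in which the boundary is $\{z_1=0\}$, and put
$$\omega_\flat=i\,\frac{dz_1\wedge d\bar z_1}{|z_1|^2}+i\sum_{k\geq2}dz_k\wedge d\bar z_k.$$
The vector field $Y_j$ is meromorphic there. It is not $z_1$ times a holomorphic combination of $z_1\partial_{z_1},\partial_{z_2},\dots,\partial_{z_N}$: otherwise $L_{Y_j}\Omega/\Omega$ would vanish along $E$, whereas $L_{Y_j}\Omega=n\Omega$. We can therefore fix a ball $\mathbb{B}$ in the $z'$-variables such that, for all large $R$,
\begin{equation}\label{e:Ylower}
|Y_j|_{\omega_\flat}\geq C^{-1}\quad\text{on}\quad\cW_R=\{R<-\log|z_1|^2<2R,\ z'\in\mathbb{B}\}.
\end{equation}

Fix $0<\beta\leq\frac14\theta G(E)$ so small that, for all $R\geq1$, the form $\omega_R=\omega_G+\beta R\,dd^c|s_E|^{2/R}$ satisfies
$$\omega_R\geq\tfrac12\omega_G+\frac{\beta}{R}|s_E|^{2/R}\,\frac i{2\pi}\partial\log|s_E|^2\wedge\bar\partial\log|s_E|^2$$
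on $Z$. Then
\begin{equation}\label{e:omegaR}
\omega_\flat\leq CR\,\omega_R\quad\text{and}\quad\omega_\flat^N\leq CR\,\omega_R^N\quad\text{on }\cW_R.
\end{equation}

We will now choose a small $\epsilon\in(0,1)$, then a large $R$, and then a small $\delta>0$. Constants $C$ depend only on the choices made so far. Constants $C'$ may also depend on $\epsilon$, and constants $C''$ on $\epsilon$ and $R$. None of them depend on $\delta$.

\medskip\noindent\emph{Step 2: The K\"ahler metrics.}
Take $P'$ and $\Lambda$ as in Proposition \ref{p:approx}(iii). Let $\psi=-\sum\Lambda(F)\log|s_F|^2$ be a potential on $Z$ for a K\"ahler form $\omega_0$ on $P'$. By \eqref{e:basic} and \eqref{e:close},
\begin{equation}\label{e:psi}
(c+2)(\psi-g)\leq\tfrac12\theta g+C'.
\end{equation}
Writing $|\Omega|^2=i^{N^2}\Omega\wedge\bar\Omega$, consider the volume form
$$\mu=e^{-(c+1)g}|\Omega|^2+\frac\epsilon R\,e^{-(c+1/R)g}|\Omega|^2$$
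on $Z$. On $P_1$, the number $A+cG$ is zero at $E$ and positive at the other boundary components. So the first summand has finite mass, and the second has mass at most $C\epsilon$. Since $\log(1+\frac\epsilon Re^{(1-1/R)g})$ is plurisubharmonic,
$$\Ric\mu\leq(c+1)\omega_G\quad\text{on }Z.$$

We next make $\mu$ smooth on $P'$. Its density with respect to $\omega_0^N$ is comparable to $\prod|s_F|^{2e_F}$, where $e_F>-1$ for all $F$ because the mass is finite, and $e_D=c+1/R-n-1>\theta-1$. Put
$$w=(1-\theta)\log|s_D|^2+\sum_{F\neq D}\log|s_F|^2,\qquad\mu=e^{u-w}\omega_0^N.$$
Both $u$ and $w$ are smooth on $Z$, tend to $-\infty$ at the boundary, and have $dd^c\geq-C''\omega_0$. The form $dd^cw|_Z$ extends smoothly to $P'$. Let $u_\delta$ and $w_\delta$ be the regularised maxima of $u$ and $w$ with $\log\delta$. These are smooth on $P'$ and satisfy the same lower bound on $dd^c$. They equal $u$ and $w$ outside a neighbourhood $T_\delta$ of the boundary, which shrinks to the boundary as $\delta\to0$.

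The smooth volume form $\mu_\delta=e^{u_\delta-w_\delta}\omega_0^N$ equals $\mu$ outside $T_\delta$, and $\mu_\delta\leq C(\mu+\omega_0^N)$ everywhere. Checking separately inside and outside $T_\delta$, we find that on $Z$,
\begin{equation}\label{e:ric}
\Ric\mu_\delta\leq\varrho:=(c+1)\omega_G+dd^c(w_\delta-w)+C''1_{T_\delta}\omega_0,\qquad\varrho\geq0.
\end{equation}

By Yau's theorem \cite{Yau}, there is a K\"ahler form $\omega=\omega_0+dd^c\varphi$ on $P'$, with $\sup\varphi=0$, such that $\omega^N$ is a constant multiple of $\mu_\delta$. For small $\delta$ this constant lies in $[C^{-1},C]$. Thus, for $R$ large and $\delta$ small,
\begin{equation}\label{e:density}
C^{-1}\frac\epsilon R\,\omega_\flat^N\leq\omega^N\leq C\frac\epsilon R\,\omega_\flat^N\quad\text{on }\cW_R.
\end{equation}
As $\delta\to0$, the densities of $\mu_\delta$ stay bounded in $L^r$ for some $r>1$. Ko{\l}odziej's estimate \cite{Kol} therefore gives $|\varphi|\leq C''$. The Chern--Levine--Nirenberg inequality then gives $\int|w|\,\omega_0\wedge\omega^{N-1}\leq C''$, so that
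\begin{equation}\label{e:tube}
\lim_{\delta\to0}\int_{T_\delta}\omega_0\wedge\omega^{N-1}=0.
\end{equation}

\medskip\noindent\emph{Step 3: The Bochner inequality.}
Pull $\kappa,\rho_j,\gamma_{jk}$ back to $P'$. Let $0\to\cO\to\cA\to T_{P'}\to0$ be the bundle whose sections above $X_j$ are the sums $\xi+f_je$, with $\xi$ a vector field and $f_k=f_j+\gamma_{jk}(\xi)$. Over $Z$ it has the holomorphic splitting $\xi\mapsto\xi+\alpha_j(\xi)e$. The image of $\pi$ under this splitting is
$$\Pi=\pi+Y_j\wedge e,$$
a nowhere vanishing holomorphic section of $\wedge^2\cA$ over $Z$. By \eqref{e:local}, the corresponding section on $P$ is holomorphic and vanishes along $D$. By Cramer's rule, the poles of $\Pi$ on $P'$ are thus bounded by $K_{P'/P}$ minus the pullback of $D$.

Let $\chi=\kappa+dd^ch$ be the $\omega$-harmonic representative of $[\kappa]$, so that $\tr_\omega\chi$ is constant. The number
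$$\int|\chi|^2\omega^N=\int(\tr_\omega\chi)^2\omega^N-N(N-1)\int\chi^2\wedge\omega^{N-2}$$
depends only on $[\kappa]$ and $\Lambda$. Hence we can fix $a>0$, independent of $R$ and $\delta$, such that $a^2\int|\chi|^2\omega^N\leq\epsilon$. Define a Hermitian metric on $\cA$ by
\begin{equation}\label{e:metric}
|\xi+f_je|^2=|\xi|_\omega^2+a^2|f_j+\partial(\rho_j+h)(\xi)|^2.
\end{equation}
Up to a constant factor, the second fundamental form of $\cO\subset\cA$ is $a\chi$. Apply the curvature formula for an extension. The off-diagonal blocks of the mean curvature of $\cA$ are multiples of $\omega^{i\bar l}\nabla_i\chi_{k\bar l}=\nabla_k\tr_\omega\chi=0$. The diagonal blocks differ from $0$ and $\Ric\omega$ by at most $Ca^2|\chi|^2$. The eigenvalues of the mean curvature of $\wedge^2\cA$ are sums of two eigenvalues for $\cA$. Writing $\Box=\tr_\omega dd^c$, we conclude from \eqref{e:ric} and the Bochner formula that
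$$\Box\log|\Pi|^2\geq-\tr_\omega\varrho-Ca^2|\chi|^2\quad\text{on }Z.$$

Now consider the smooth function
$$v=\log|\Pi|^2+\theta g+(w_\delta-w)+(c+2)(g-\psi-\varphi)+\beta R\,(|s_E|^{2/R}-1)$$
on $Z$. Since $\Box(\psi+\varphi)=N$, it satisfies
\begin{equation}\label{e:boch}
\Box v\geq f:=\tr_\omega\omega_R-(c+2)N-Ca^2|\chi|^2-C''1_{T_\delta}\tr_\omega\omega_0.
\end{equation}

\medskip\noindent\emph{Step 4: Integration.}
Along $D$, the coefficients of $-\log|s_D|^2$ in the first four terms of $v$ are at most $-1$, $\theta$, $1-\theta$ and $0$. These add up to zero. Along any other boundary component $F$, the corresponding sum is at most
$$(A_P-1-d)(F)+\theta G(F)+1+(c+2)G(F)\leq(c+3)A_P(F),$$
by \eqref{e:basic}. Put $B=(c+3)\sum_{F\neq D}A_P(F)F$. Then $B\cdot\Lambda^{N-1}\leq C\epsilon$, and the function
$$\tilde v=\max\{v,\sqrt R\}+\sum_FB(F)\log|s_F|^2$$
is bounded above.

Let $\Sigma=\{v>\sqrt R\}\subset Z$. Kato's inequality gives $\Box\max\{v,\sqrt R\}\geq1_\Sigma f$ on $Z$, and $f$ is bounded below. So $\tilde v$ extends to a quasi-subharmonic function on $P'$. Its Laplacian is a measure of total mass zero whose restriction to the boundary is nonnegative. It follows that
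$$\int_\Sigma f\,\omega^N\leq N\,B\cdot\Lambda^{N-1}\leq C\epsilon.$$
Using \eqref{e:tube}, \eqref{e:boch} and the choice of $a$, we obtain, for small $\delta$,
\begin{equation}\label{e:key}
\int_\Sigma(\tr_\omega\omega_R)\,\omega^N\leq C\int_\Sigma\omega^N+C\epsilon.
\end{equation}

\medskip\noindent\emph{Step 5: Polynomial bounds on most of a chart.}
Let $(\cW,\omega_\flat)$ be either $(\cW_R,\omega_\flat)$ or a fixed relatively compact coordinate ball in $Z$ with its flat metric. We claim that
\begin{equation}\label{e:poly}
R^{-C'}\omega_\flat\leq\omega\leq R^{C'}\omega_\flat,\qquad|\partial h|_{\omega_\flat}\leq R^{C'}
\end{equation}
outside a subset of $\cW$ of $\omega_\flat$-volume at most $C'/R$.

In both cases $\omega_\flat\leq C'R\,\omega_R$ and $\omega_\flat^N\leq C'R\,\omega^N$ on $\cW$, by \eqref{e:omegaR} and \eqref{e:density}. Since $\omega_R$ has bounded potentials on $P_1$, we have $\int_Z\omega\wedge\omega_R^{N-1}\leq\Lambda\cdot G^{N-1}$. Hence
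$$\int_\cW(\tr_{\omega_\flat}\omega)\,\omega_\flat^N\leq R^{C'}.$$
Chebyshev's inequality gives the upper bound on $\omega$. The lower bound then follows from the lower bound on $\omega^N$.

Next, $\Box h=\tr_\omega\chi-\tr_\omega\kappa$ and $\kappa\geq0$, so $\int|\Box h|\,\omega^N\leq2N[\kappa]\cdot\Lambda^{N-1}\leq C'$. Normalise $h$ to have median zero on $(\cW,\omega_\flat)$, and let $h_M$ be its truncation to $[-M,M]$. Integration by parts on $P'$ gives $\int|\partial h_M|_\omega^2\,\omega^N\leq C'M$. Since $|\partial h_M|_{\omega_\flat}^2\leq(\tr_{\omega_\flat}\omega)|\partial h_M|_\omega^2$, the Cauchy--Schwarz inequality yields
$$\int_\cW|\partial h_M|_{\omega_\flat}\,\omega_\flat^N\leq R^{C'}\sqrt M.$$
The $L^1$ Poincar\'e constant of $\cW$ is at most $C'R$, so $\int_\cW|h_M|\,\omega_\flat^N$ obeys a bound of the same form. Thus $\{|h|\geq M\}\cap\cW$ has volume at most $R^{C'}/\sqrt M$. Taking $M$ to be a large power of $R$ and using Chebyshev's inequality again proves \eqref{e:poly}.

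Suppose that the closure of $\cW$ lies above $X_j$, so that $|\partial\rho_j|_{\omega_\flat}\leq C'$. Wherever \eqref{e:poly} holds, the metric \eqref{e:metric} then agrees with $|\xi|_{\omega_\flat}^2+|f_j|^2$ up to a factor of $R^{C'}$.

\medskip\noindent\emph{Step 6: The contradiction.}
We first bound the right-hand side of \eqref{e:key}. Choose a finite union $K$ of relatively compact coordinate balls in $Z$, each with closure above a chart of $X$, such that $\int_{Z\setminus K}e^{-(c+1)g}|\Omega|^2\leq\epsilon$. Then $\int_{Z\setminus K}\omega^N\leq C\epsilon$ for small $\delta$. By Step 5,
$$v\leq C'\log R-(c+2)\varphi$$
on $K$, outside a set of volume at most $C'/R$. Moreover, $\int|\varphi|\,\omega_0^N\leq C'$, because $\varphi$ is $\omega_0$-plurisubharmonic with supremum zero. The density of $\omega^N$ on $K$ is at most $C'$, so $\int_{\Sigma\cap K}\omega^N\leq C'/\sqrt R$. For large $R$, the right-hand side of \eqref{e:key} is therefore at most $C\epsilon$.

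We now bound the left-hand side. By Step 5 and \eqref{e:Ylower}, $|\Pi|\geq R^{-C'}$ on at least half of $\cW_R$ by volume. At such points, \eqref{e:psi} and the inequalities $\varphi\leq0$ and $g\geq G(E)R-C$ give
$$v\geq\tfrac12\theta G(E)R-\beta R-C'\log R>\sqrt R$$
for large $R$. Hence $\int_{\Sigma\cap\cW_R}\omega^N\geq C^{-1}\epsilon$ by \eqref{e:density}. On $\cW_R$, \eqref{e:omegaR} and \eqref{e:density} also give
$$\tr_\omega\omega_R\geq N\big(\omega_R^N/\omega^N\big)^{1/N}\geq C^{-1}\epsilon^{-1/N}.$$
Thus \eqref{e:key} implies that $\epsilon^{1-1/N}\leq C\epsilon$, with $C$ independent of $\epsilon$. This is false for small $\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

We need the following obstruction to affineness, which does not rely on Section \ref{s:fano}.

\begin{theorem}\label{t:obstruction}
Let $\Gamma\subset D$ be an irreducible curve with $D\cdot\Gamma<0$. Suppose that there is an $\R$-divisor $M$ on $P$, with support disjoint from $\Gamma$, whose cohomology class is $[D]+\tau[\kappa]$ for some $\tau\neq0$. Then $Z$ is not affine.
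\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}, assuming Theorem \ref{t:obstruction}]
Let $Z$ be affine. By Theorem \ref{t:fano}, the vanishing, cone and base point free theorems \cite[Theorems 2.70, 3.7 and 3.3]{KM} apply to $P$. They give the following.

$\bullet$ $H^2(P,\cO_P)=0$, so that $[\kappa]$ is the class of an $\R$-divisor.

$\bullet$ The cone of curves of $P$ is generated by finitely many curves.

$\bullet$ Every nef Cartier divisor on $P$ is semiample.

Suppose that $D$ is not nef. The class $[D]+\lambda[\kappa]$ is ample for large $\lambda$, so there is $\tau>0$ such that $L=[D]+\tau[\kappa]$ is nef but not ample. Then $L\cdot\Gamma=0$ for some irreducible curve $\Gamma$. This curve does not lie in a fibre of $P\to X$, because $L$ is ample on the fibres. Hence $D\cdot\Gamma=-\tau\int_\Gamma\kappa<0$, and $\Gamma\subset D$.

The nef cone is rational polyhedral, so $L$ is a positive linear combination of globally generated line bundles. Each of them has degree zero on $\Gamma$, and hence has a section with no zeros on $\Gamma$. This produces a divisor $M$ as in Theorem \ref{t:obstruction}, which is a contradiction. So $D$ is nef. It is also big, so $(D|_D)^{2n-1}=D^{2n}>0$. Thus $T_X$ is nef and big.

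The converse is due to Greb and Wong \cite{GW}; here is the argument. If $T_X$ is nef and big, then so is $D=-\frac1{n+1}K_P$. Hence $D$ is semiample, and $Z$ is proper over an affine variety. The forms $\alpha_j+\partial\rho_j$ glue to a $1$-form on $Z$ with differential $\sigma+\bar\partial\partial\rho_j$. So $\kappa$ has degree zero on any compact curve in $Z$. Such a curve would lie in a fibre of $Z\to X$, which is impossible. The proper map is therefore finite, and $Z$ is affine.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:obstruction}]
By the $\partial\bar\partial$-lemma, there is a function $\phi$ on $P$ with $dd^c\phi=[M]-[D]-\tau\kappa$ as currents. Away from the support of $M$, the forms $\zeta_j=\partial(\rho_j+\phi/\tau)$ are holomorphic except for logarithmic poles along $D$. The forms $\alpha_j+\zeta_j$ agree on overlaps. Let $Y$ be the vector field on $Z\setminus\operatorname{supp}M$ defined by $\iota_Y\sigma=\alpha_j+\zeta_j$.

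Up to sign, $Y-Y_j$ is the contraction of $\pi$ with $\zeta_j$. By \eqref{e:local}, it follows that $Y=t(-\partial_t+\xi)$, where $\xi$ is holomorphic and tangent to $D$. Thus the local vector fields $Y/t$ define a nonsingular holomorphic foliation by curves in a neighbourhood of $\Gamma$, transverse to $D$. Its leaves play the role of the rays of the normal cone.

Let $\tilde\Gamma$ be the normalisation of $\Gamma$. Locally on $\tilde\Gamma$, parametrise the leaf through the image of $y\in\tilde\Gamma$ by a holomorphic map $s\mapsto\Phi(y,s)$, so that $t\circ\Phi$ is $s$ times a unit. Let $f$ be a regular function on $Z$. Then $f\circ\Phi$ is meromorphic, with poles only along $\{s=0\}$. The order $k$ of this pole does not depend on the parametrisation. It is the same in all charts, because $\tilde\Gamma$ is connected.

If $k>0$, then the functions $(t^kf)\circ\Phi|_{s=0}$ define a nonzero holomorphic section of the pullback of $\cO_P(kD)$ to $\tilde\Gamma$. This bundle has negative degree, so $f\circ\Phi$ has no pole after all. Hence every regular function on $Z$ stays bounded along a leaf as it approaches $D$. In particular, $Z$ admits no closed embedding into an affine space.
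\end{proof}

\appendix
\section{Approximation by ample divisors}\label{s:app}

We prove Proposition \ref{p:approx}. Parts (i) and (ii) are standard. Part (iii) provides, in our situation, Fujita approximations with small relative canonical divisor, of the kind considered by Li \cite{Li}.

On a model that resolves the base ideal $\mathfrak b_m$ of $|mD|$, we also write $U_m$ for the $\Q$-divisor $\sum U_m(F)F$. Thus $mU_m$ is the moving part of $|mD|$, and $\ord_F\mathfrak b_m=m(d-U_m)(F)$. Notice that $U_{lm}\geq U_m$.

\begin{proof}[Proof of Proposition \ref{p:approx}]
(i) For large $m$, the space $H^0(P,mD)$ contains the coordinates of a closed embedding of $Z$. Then $U_m$ is big and its support is the whole boundary. So $D$ is big, and $U\geq U_m\geq bd$ for some $b>0$.

Let $H$ be very ample on $P$, and put $H'=K_P+(N+1)H$. Let $\mathcal J_k$ be the asymptotic multiplier ideal of $kD$. Then $\cO_P(H'+kD)\otimes\mathcal J_k$ is globally generated, and $\mathfrak b_{kl}\subset\mathcal J_k^{\,l}$ for all $l$; see \cite[Section 11.2]{Laz}. The second fact gives $\ord_F\mathcal J_k\leq k(d-U)(F)$.

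Since $Z$ is affine, there is an $m_0$ such that the base ideal $\mathfrak c$ of $|m_0D-H'|$ is trivial on $Z$. Hence $\ord_F\mathfrak c\leq Cd(F)$. For $m>m_0$ we have $\mathfrak c\,\mathcal J_{m-m_0}\subset\mathfrak b_m$. Therefore $m(d-U_m)\leq Cd+m(d-U)$, as required.

(ii) A nonconstant regular function on $Z$ has a pole along $D$, so $U_m(D)=1$ for all sufficiently divisible $m$. We only use such $m$ from now on. Take a model that contains $E_0$ and resolves $\mathfrak b_m$. Adding a large multiple of $U_m$ to an ample divisor supported on its boundary, and rescaling, gives a polarisation $G_0$. Then $(1-s)U_m+sG_0$ is a polarisation for all rational $s\in(0,1)$. By (i), it has the required property if $m$ is large and $s$ is small.

(iii) If $G$ is a polarisation, then $kG$ minus the pullback of $H$ is globally generated for large divisible $k$. Pushing forward gives a member of $|kD-H|$ that does not contain $D$. So $D$ is not contained in the augmented base locus of $\cO_P(D)$. Under this hypothesis, Fujita approximation for restricted volumes \cite[Theorem 2.13]{ELMNP} states that, as $m$ becomes large and divisible,
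$$D\cdot U_m^{N-1}\longrightarrow\limsup_{k\to\infty}\frac{h^0(P,kD)-h^0(P,(k-1)D)}{k^{N-1}/(N-1)!}.$$
Here $D$ on the left is the strict transform. Summing over $k$ shows that the right-hand side is at least $\vol(D)$. On the other hand,
$$\vol(D)\geq U_m^N=D\cdot U_m^{N-1}+\sum_{F\neq D}U_m(F)\,F\cdot U_m^{N-1}.$$
Since $U_m\geq\frac12bd$ for large $m$, we conclude that
\begin{equation}\label{e:mass}
U_m^N\to\vol(D),\qquad\sum_{F\neq D}d(F)\,F\cdot U_m^{N-1}\to0.
\end{equation}

It remains to replace $d$ by $A_P$. Suppose that $F\cdot U_m^{N-1}>0$, so that the morphism given by $|mU_m|$ is generically finite on $F$. Choose $f_0,\dots,f_{N-1}\in H^0(P,mD)$ such that $\ord_Ff_i=-mU_m(F)\neq0$ and the ratios $f_i/f_0$ ($i\geq1$) are algebraically independent on $F$. Then $d\log f_0\wedge\dots\wedge d\log f_{N-1}$ has a pole of order exactly one along $F$. Write $df_0\wedge\dots\wedge df_{N-1}=J\Omega$. Counting poles along $D$ shows that $J\in H^0(P,NmD)$. Therefore, by (i),
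$$A(F)=-NmU_m(F)-\ord_FJ\leq Nm(U-U_m)(F)\leq Cd(F),$$
with $C$ independent of $m$ and $F$. So \eqref{e:mass} also holds with $A_P$ in place of $d$.

Finally, fix a large divisible $m$ and a model $P'$ that dominates $P_1$ and resolves $\mathfrak b_m$. Take $\Lambda=(1-s)U_m+sG_0$ as in (ii), with $s$ sufficiently small.
\end{proof}

\end{document}
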